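\documentclass[11pt]{amsart}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand\C{{\bf C}}
\newcommand\R{{\bf R}}
\newcommand\Q{{\bf Q}}
\newcommand\Qbar{\overline{\Q}}
\renewcommand\P{{\bf P}}
\newcommand\eps{\varepsilon}
\renewcommand\phi{\varphi}
\newcommand\M{\mathrm{M}}
\newcommand\MP{\mathrm{MP}}
\newcommand\vol{\operatorname{vol}}
\newcommand\ord{\operatorname{ord}}
\newcommand\Res{\operatorname{Res}}
\newcommand\hhat{\hat{h}}
\newcommand\cV{{\mathcal V}}
\newcommand\cP{{\mathcal P}}
\newcommand\head[1]{\bigskip\noindent{\bf #1}}

\begin{document}

\title{Volumes of algebraic families of rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\M_d$ be the moduli space of rational maps of degree $d\geq 2$. We prove that the volumes of the subvarieties of $\M_d$, measured by the bifurcation current, form a closed and well-ordered set of order type $\omega^\omega$, as do the volumes of hyperbolic $3$-manifolds. For curves of polynomials the set of volumes is discrete, and curves of bounded volume degenerate to only finitely many trees. For a single rational map over a complex function field, the canonical heights are also well ordered. They are discrete over every finite extension exactly when all limits of the maximal measures have finitely many atoms.
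\end{abstract}

\maketitle
\thispagestyle{empty}

\section{Introduction}

In this article we determine the order structure of the numbers that measure degeneration in algebraic families of rational maps. For $d\geq 2$, let $\M_d$ be the affine variety of M\"obius conjugacy classes of rational maps of degree $d$ \cite{Si}, and let $\MP_d\subset\M_d$ be the locus of polynomials. DeMarco \cite{De3} found that polynomials degenerate in a finite way: limits of their maximal measures have finite support, and finitely many blow-ups resolve all the iterate maps. Both statements fail for rational maps. We show that this difference persists when all algebraic families are considered at once, and that for rational maps finiteness is replaced by well-ordering.

\head{Volumes.}
Let $L(f)$ be the Lyapunov exponent of $f$ with respect to its measure of maximal entropy $m(f)$. The function $L$ is continuous and plurisubharmonic, and $dd^cL$ is the bifurcation current \cite{De1}. The {\em volume} of an irreducible subvariety $V\subset \M_d$ of dimension $k\geq 1$ is
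$$\vol(V)=\int_{V_{\rm reg}}(dd^cL)^k,$$
where $dd^c\log|z|=\delta_0$. For a curve, this is the sum of the canonical heights of the critical points over its function field. For $V=\M_d$, it governs the asymptotic count of hyperbolic components \cite{GOV}.

By the theorem of J{\o}rgensen and Thurston \cite[Ch.~6]{Th}, the volumes of finite-volume hyperbolic $3$-manifolds form a closed, well-ordered set of type $\omega^\omega$. Our first result is a counterpart for rational maps.

\begin{theorem}\label{volumes}
For each $d\geq 2$, the volumes of the irreducible subvarieties of $\M_d$ form a closed, well-ordered subset of $\R$ of order type $\omega^\omega$. The same is true of the volumes of the irreducible curves. The subvarieties of volume at most a given number belong to finitely many algebraic families.
\end{theorem}

Thus every real number is followed by an interval containing no volumes, while volumes accumulate from below to every finite order. The role of Dehn filling is played by making a parameter at a puncture into a root of unity (\S\ref{moduli}).

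\begin{cor}\label{nodivisor}
No projective compactification of $\M_d$ carries an $\R$-Cartier divisor whose degree on the closure of each irreducible curve $C\subset\M_d$ is $\vol(C)$.
\end{cor}

\head{Polynomials.}
A polynomial with disconnected Julia set determines a metrized tree with dynamics, and these trees form the boundary of the DeMarco--McMullen compactification of $\MP_d$ \cite{DM}. At each puncture of an algebraic curve in $\MP_d$, the normalized trees converge. We call the limit the {\em tree at the puncture}.

\begin{theorem}\label{finitetrees}
Fix $d\geq 2$ and $R>0$. The irreducible curves in $\MP_d$ of volume at most $R$ have only finitely many distinct volumes, and only finitely many trees occur at their punctures.
\end{theorem}

\head{Canonical heights.}
Let $f$ be a rational map of degree $d\geq2$ over the function field $K$ of a complex curve. If $K'=\C(B)$ is a finite extension of $K$, with $B$ smooth and projective, each $a\in\P^1(K')$ has a canonical height
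$$\hhat_f(a)=\lim_{n\to\infty}d^{-n}\deg\big(f^n(a):B\to\P^1\big).$$
Let $H(f,K')$ be the set of these numbers. It is known to have a gap above $0$, by work of Benedetto \cite{Be} and Baker \cite{Ba}; see also \cite{De4}, \cite{Zh}.

A {\em limit measure} of $f$ is a weak limit of $m(A_tf_tA_t^{-1})$ as $t$ tends to a point of $B$, for some finite extension $K'=\C(B)$ and some $A\in\mathrm{PGL}_2(K')$. For a polynomial, every limit measure has finitely many atoms, by \cite[Theorem 1.1]{De3}. This property turns out to decide the structure of the set of heights.

\begin{theorem}\label{heights}
The set $H(f,K')$ is closed and well ordered, for every finite extension $K'$ of $K$.
\begin{enumerate}
\item If every limit measure of $f$ has finitely many atoms, then $H(f,K')$ is discrete, of order type $\omega$, for every $K'$.
\item Otherwise there is a finite extension $K_0$ of $K$ such that $H(f,K')$ has order type $\omega^\omega$ for every $K'\supset K_0$.
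\end{enumerate}
\end{theorem}

We do not decide whether the heights, or the volumes of curves, are always rational numbers; see \cite{DG} for this problem. The gaps and the finiteness statements above come from Noetherian induction and are not effective.

\head{Background.}
The idea of deducing well-ordering from Zariski semicontinuity comes from the study of dynamical degrees by Xie \cite{Xi} and Blanc and Cantat \cite{BC}; in that setting the ordinal was computed by Bot \cite{Bo}. The description of heights and volumes as masses of currents and as limits of intersection numbers is developed in \cite{GV} and \cite{YZ}. The special role of roots of unity at the boundary of $\M_2$ appears in \cite{De2} and \cite{BG}.

The main outside input is Ingram's theorem. Fix a closed embedding of $\M_d$ in an affine space, defined over $\Q$, and use it to define degrees and a Weil height $h$. The Latt\`es maps lie in an algebraic subset $\Lambda\subset\M_d$ of dimension at most $1$ \cite{Mi}. By \cite[Theorem 1]{In}, there are constants $c,c'>0$ such that
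\begin{equation}\label{ingram}
\sum_{z\text{ critical}}\hhat_f(z)\geq c\,h(f)-c'
\qquad\text{for all } f\in\M_d(\Qbar)\setminus\Lambda .
\end{equation}
Here $\hhat_f$ is the canonical height over $\Qbar$, and critical points are counted with multiplicity.

For $E\subset\R$, let $E^{(1)}$ be its set of accumulation points in $\R$, and let $E^{(n+1)}=(E^{(n)})^{(1)}$. These operations commute with finite unions. A closed, well-ordered set $E\subset[0,\infty)$ is homeomorphic to its ordinal. Its type is therefore at most $\omega^\omega$ if each bounded part of $E$ has an empty derived set of some finite order, and at least $\omega^\omega$ if no $E^{(n)}$ is empty.

\section{Masses and potentials}\label{masses}

We collect here the facts from pluripotential theory that we need. Varieties are quasi-projective over $\C$. A {\em very general} point is one outside a countable union of proper closed subvarieties.

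\head{Admissible functions.}
Let $X\subset\C^N$ be a smooth affine variety, and put $\rho(x)=\frac12\log(1+\|x\|^2)$. A {\em model function} on $X$ is a function $r\log\|H\|$, where $r>0$ and $H:X\to\C^m\setminus\{0\}$ is a regular map. A continuous plurisubharmonic function $g$ on $X$ is {\em admissible} if for each $\eps>0$ there is a model function $u$ with
$$|g-u|\leq\eps\rho+O(1).$$
An admissible function is at most $A\rho+O(1)$ for some constant $A$.

\head{Mixed masses.}
Let $V$ have pure dimension $k$, and let $\phi:V\to X$ be a morphism. For admissible $g_1,\dots,g_k$, set
$$(g_1\cdots g_k)_V=\int_{V_{\rm reg}}dd^c(g_1\circ\phi)\wedge\dots\wedge dd^c(g_k\circ\phi).$$
The product is that of Bedford and Taylor \cite{BT}. It is symmetric, additive in each entry, and continuous under locally uniform limits, and it gives no mass to subvarieties of lower dimension.

If the $g_j=r_j\log\|H_j\|$ are model functions, then $(g_1\cdots g_k)_V$ is $r_1\cdots r_k$ times an intersection number: that of the pullbacks of $\mathcal O(1)$, on any projective model of $V$ to which the maps $[H_j\circ\phi]$ extend.

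The mixed mass is monotone: if $g_j\leq g_j'+O(1)$ for all $j$, then
$$(g_1\cdots g_k)_V\leq(g_1'\cdots g_k')_V .$$
Indeed, on a smooth compactification of $V_{\rm reg}$ to which $\phi$ extends as a map into $\P^N$, the functions $(g_j-A\rho)\circ\phi$ and $(g'_j-A\rho)\circ\phi$ are potentials of cohomologous positive currents, for large $A$. They are locally bounded outside a divisor. For such currents, less singular potentials give larger non-pluripolar mass \cite[Theorem 1.16]{BEGZ}.

Suppose now that $g_j$ and $u_j$ are admissible and at most $A\rho+O(1)$, and that $|g_j-u_j|\leq\eps\rho+O(1)$. Changing one entry at a time gives
\begin{equation}\label{estimate}
\big|(g_1\cdots g_k)_V-(u_1\cdots u_k)_V\big|\leq kA^{k-1}\eps\,(\rho^k)_V .
\end{equation}

\head{The Lyapunov exponent.}
Let $X_d$ be the variety of pairs $F$ of binary forms of degree $d$ with $\Res F\neq0$, embedded by $(F,1/\Res F)$. It maps onto $\M_d$. The B\'ezout identities for the resultant give
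$$\big|\log\|F(p)\|-d\log\|p\|\big|\leq C(1+\rho(F))$$
for all $p\in\C^2\setminus\{0\}$. Hence the escape rate $G_F(p)=\lim d^{-n}\log\|F^n(p)\|$ satisfies
\begin{equation}\label{green}
\big|G_F(p)-d^{-n}\log\|F^n(p)\|\big|\leq Cd^{-n}(1+\rho(F)).
\end{equation}
In particular, $G_F(z,1)$ is admissible on $X_d\times\C$.

Factor the Jacobian as $\det DF(p)=\prod_{j=1}^{2d-2}c_j\wedge p$, and put $g(F)=\sum_jG_F(c_j)$. DeMarco's formula \cite{De1} reads
$$L(f)=g(F)-\frac2d\log|\Res F|-\log d,$$
so $dd^cg$ is the pullback of $dd^cL$. Let $R_n(F)$ be the vector of coefficients of the binary form $p\mapsto\prod_jF^n(c_j)\wedge p$. Being a resultant, it is polynomial in $F$, and it does not vanish on $X_d$. Since $\log\|R_n(F)\|$ and $\sum_j\log\|F^n(c_j)\|$ differ by an amount bounded in terms of $d$, inequality (\ref{green}) shows that $g$ is admissible, with approximating model functions
$$g_n=d^{-n}\log\|R_n\|.$$

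Let $V$ be a smooth curve mapping to $X_d$, on which the critical points of the resulting family $f$ can be marked. By (\ref{estimate}) and Gauss's lemma,
\begin{equation}\label{curvemass}
(g)_V=\lim_{n\to\infty}d^{-n}\deg\,[R_n\circ\phi]=\sum_j\hhat_f(c_j).
\end{equation}
The first equality holds without the marking.

\section{Semicontinuity statements}

The two lemmas of this section are used for both volumes and heights.

\head{Generic values.}
Call a function $v:S\to\R$ on a variety $S$ {\em generically maximal} if each irreducible closed subvariety $Z\subset S$ has a number $v_Z$ with the following property. For every $\eps>0$, the inequalities
$$v_Z-\eps<v\leq v_Z$$
hold on a dense Zariski open set $Z_\eps\subset Z$. Then $v=v_Z$ at very general points of $Z$.

\begin{lemma}\label{ordinal}
If $v$ is generically maximal and $\dim S\leq n$, then $E=v(S)$ is compact and well ordered, and $E^{(n+1)}$ is empty.
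\end{lemma}

\proof
We use induction on $n$, the case $n=0$ being clear. We may assume $S$ is irreducible. Outside the interval $I_\eps=[v_S-\eps,v_S]$, the set $E$ coincides with $E_\eps=v(S\setminus S_\eps)$. By induction, $E_\eps$ is compact and well ordered, and $E_\eps^{(n)}$ is empty.

It follows that $E$ is bounded. Any real number other than $v_S$ lies outside $I_\eps$ for small $\eps$, and $v_S\in E$. So $E$ is closed and $E^{(n)}\subset\{v_S\}$. Finally, a strictly decreasing sequence in $E$ would eventually avoid some $I_\eps$, and so would contradict the well-ordering of $E_\eps$.
\qed

\begin{lemma}\label{family}
Let $\cV\to Z$ be a dominant morphism of irreducible varieties, whose general fiber $V_s$ has dimension $k$. Let $\phi:\cV\to X$ be a morphism and $g$ an admissible function on $X$. Then there is a number $v_Z$ such that, for every $\eps>0$,
$$v_Z-\eps<(g^k)_{V_s}\leq v_Z$$
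for all $s$ in a dense Zariski open subset of $Z$.
\end{lemma}

\proof
Removing a proper closed subset of $\cV$ does not change the mass of a general fiber. So we may assume that $\cV\to Z$ is a smooth surjective morphism of smooth varieties. Put $v(s)=(g^k)_{V_s}$.

If $u=r\log\|H\|$ is a model function, then $(u^k)_{V_s}$ is constant on a dense open subset of $Z$. To see this, compactify $\cV$ over $Z$ so that $[H\circ\phi]$ extends. Over a dense open set the compactification is flat, and its fibers are reduced and contain the $V_s$ as dense subsets. Intersection numbers are constant there.

Apply this to $\rho$ and to model functions approximating $g$. By (\ref{estimate}), for each $\eps>0$ the function $v$ is within $\eps$ of a constant on a dense open set. Any two dense open sets meet, so these constants converge to a number $v_Z$. Thus $|v-v_Z|<\eps$ on a dense open set for every $\eps$, and $v=v_Z$ at very general points.

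If $\chi$ is continuous with compact support in $\cV$, then $\int_{V_s}\chi\,(dd^c(g\circ\phi))^k$ is continuous in $s$, as one sees in local product coordinates. Taking the supremum over $0\leq\chi\leq1$ shows that $v$ is lower semicontinuous in the Euclidean topology. Very general points are dense in that topology, so $v\leq v_Z$ throughout.
\qed

\section{Volumes in moduli space}\label{moduli}

In this section we prove Theorem \ref{volumes}. From now on, $g$ denotes the potential on $X_d$ defined in \S\ref{masses}.

\head{Bounded families.}
Let $S_{k,\delta}$ be the open subset of the Chow variety of the projective closure of $\M_d$ that parameterizes the irreducible $k$-dimensional subvarieties of $\M_d$ of degree at most $\delta$.

\begin{lemma}\label{chow}
The volume is generically maximal on $S_{k,\delta}$.
\end{lemma}

\proof
Let $Z\subset S_{k,\delta}$ be irreducible and closed, and let $\cV\subset Z\times\M_d$ be the component of the incidence variety that dominates $Z$. Since $X_d\to\M_d$ is surjective, the map $\cV\to\M_d$ lifts to $X_d$ on an irreducible finite \'etale cover $\cV'$ of a dense open subset of $\cV$. If $e$ is the degree of the cover, then $(g^k)_{V'_s}=e\vol(V_s)$ for general $s\in Z$. Now apply Lemma \ref{family}.
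\qed

\begin{lemma}\label{degree}
Let $c$ be the constant in (\ref{ingram}). Every irreducible subvariety $V\subset\M_d$ of dimension $k\geq1$ that is not contained in $\Lambda$ satisfies
$$\vol(V)\geq c^k\deg V .$$
\end{lemma}

\proof
Suppose first that $V$ is a curve defined over $\Qbar$. Choose a smooth curve over $\Qbar$, mapping to $V$ with degree $e$, which carries a family $f_t$ with marked critical points $c_j$. Let $h_0$ be a Weil height on its completion, attached to a divisor of degree $1$. Call and Silverman \cite[Theorem 4.1]{CS} show that
$$\hhat_{f_t}(c_j(t))/h_0(t)\to\hhat_f(c_j)\qquad\text{as } h_0(t)\to\infty .$$
Also $h(f_t)/h_0(t)\to e\deg V$, and only finitely many $f_t$ lie in $\Lambda$. So (\ref{ingram}) and (\ref{curvemass}) give $e\vol(V)\geq c\,e\deg V$.

Next let $V$ be a curve not defined over $\Qbar$, and let $Z$ be the closure over $\Qbar$ of its Chow point. By (\ref{curvemass}), the volume of a curve is invariant under the automorphisms of $\C$ over $\Qbar$. The conjugates of $V$ are Zariski dense in $Z$, so they meet every $Z_\eps$, and $\vol(V)$ is the generic value on $Z$. Each $Z_\eps$ also contains a curve $V'\not\subset\Lambda$ defined over $\Qbar$. Therefore $\vol(V)\geq\vol(V')\geq c\deg V$.

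For general $k$, take a finite \'etale cover $W$ of a smooth dense open subset of $V\setminus\Lambda$, with a lift to $X_d$. Let $\sigma$ be the model function on $X_d$ obtained by pulling back $\frac12\log(1+\|x\|^2)$ from $\M_d$. We have shown that $(g)_C\geq c\,(\sigma)_C$ for every curve $C\subset W$. If $u_1,\dots,u_{k-1}$ are model functions, Crofton's formula expresses $dd^cu_1\wedge\dots\wedge dd^cu_{k-1}$ on $W$ as a positive multiple of an average of algebraic curves. Hence
$$(u_1\cdots u_{k-1}\,g)_W\geq c\,(u_1\cdots u_{k-1}\,\sigma)_W .$$
Take each $u_i$ equal to $g_n$ or $\sigma$, and let $n\to\infty$ using (\ref{estimate}). This gives
$$(g^{j+1}\sigma^{k-j-1})_W\geq c\,(g^j\sigma^{k-j})_W\qquad\text{for }0\leq j<k .$$
So $(g^k)_W\geq c^k(\sigma^k)_W$. Divide by the degree of the cover.
\qed

\head{Filling a puncture.}
To produce accumulation points, we use the maps
$$f_{s,t}(z)=sz^{d-1}+\frac{t}{z-1},$$
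which have degree $d$ when $st\neq0$, and their lifts
$$F_{s,t}(z,w)=\big(sz^{d-1}(z-w)+tw^d,\ w^{d-1}(z-w)\big).$$
Let $\Omega$ be the infinite set of roots of unity whose order is prime to $d-1$. By the order of a vector of Puiseux series we mean the least order of its entries.

\begin{lemma}\label{filling}
Let $t(s)$ be a polynomial with a simple zero at $a\neq0$, and set
$$\lambda=\lim_{n\to\infty}d^{-n}\ord_{s=a}R_n(F_{s,t(s)}).$$
Then $\lambda=1/d$ if $a$ is not a root of unity, and $\lambda>1/d$ if $a\in\Omega$.
\end{lemma}

\proof
Work over the field of Puiseux series in $s-a$, so that $\ord t=1$. For a point $p$ of $\P^1$, represented by a vector of order $0$, put $\tau(p)=\ord F(p)$. The Jacobian of $F$ is
$$d\,w^{d-2}\big((d-1)sz^{d-2}(z-w)^2-tw^d\big).$$
Its coefficient vector has order $0$, so we can choose every $c_j$ of order $0$. By Gauss's lemma and homogeneity,
$$\lambda=\sum_j\sum_{n\geq0}d^{-n-1}\,\tau(f^n(c_j)).$$

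The reduction of $F$ is $(z-w)\cdot(az^{d-1},w^{d-1})$. So $\tau(p)>0$ if $p$ reduces to $1$. If $p$ reduces to $\bar p\neq1$, then $\tau(p)=0$ and $f(p)$ reduces to $q(\bar p)$, where $q(z)=az^{d-1}$.

There are $2d-4$ critical points that reduce to $0$ or $\infty$. These points are fixed by $q$, so such critical points contribute nothing. The other two satisfy $\ord(c_j-1)=1/2$. For them $\tau(c_j)=1/2$, and $f(c_j)$ reduces to $a=q(1)$. It follows that $\lambda\geq1/d$, with strict inequality exactly when $1$ is periodic under $q$.

Each $q^n(1)$ with $n\geq1$ is a positive power of $a$, so $1$ is not periodic unless $a$ is a root of unity. If $a\in\Omega$, then $q$ permutes the finite group generated by $a$, and $1$ is periodic.
\qed

\begin{prop}\label{accumulation}
Let $E$ be the set of volumes of irreducible curves in $\M_d$. Then $E^{(k)}$ is nonempty for every $k\geq1$.
\end{prop}

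\proof
Let $S$ be the variety of points $a=(a_1,\dots,a_k)\in\C^k$ with distinct nonzero coordinates. Put $t_a(s)=\prod_i(s-a_i)$, and map the curve $V_a=\{s\in\C: s\,t_a(s)\neq0\}$ to $X_d$ by $s\mapsto F_{s,t_a(s)}$. By Lemma \ref{family}, the function $v(a)=(g)_{V_a}$ is generically maximal. By (\ref{curvemass}),
$$v(a)=-\lambda_0(a)-\lambda_\infty(a)-\sum_{i=1}^k\lambda_i(a),$$
where the terms are the limits of $d^{-n}\ord R_n(F_{s,t_a(s)})$ at $s=0$, $s=\infty$ and $s=a_i$.

The vector $R_n(F_{s,t_a(s)})$ is polynomial in $(s,a)$, so each of these orders can only increase when $a$ is specialized. Thus, on any irreducible subvariety of $S$, each of the functions $\lambda_0,\lambda_\infty,\lambda_1,\dots,\lambda_k$ takes its minimum at very general points.

For $0\leq j\leq k$ and distinct $\zeta_1,\dots,\zeta_j\in\Omega$, let $Z=Z(\zeta_1,\dots,\zeta_j)$ be the subvariety where $a_i=\zeta_i$ for all $i\leq j$. Suppose $j<k$, and consider $Z'=Z(\zeta_1,\dots,\zeta_j,\zeta)$ as $\zeta$ runs through the remaining elements of $\Omega$. By Lemma \ref{filling}, $\lambda_{j+1}$ is strictly larger on $Z'$ than at very general points of $Z$, and no other term is smaller. So $v_{Z'}<v_Z$. On the other hand, all but finitely many of the hypersurfaces $Z'$ meet $Z_\eps$, and for these $v_{Z'}>v_Z-\eps$. Hence $v_Z$ is an accumulation point of the numbers $v_{Z'}$.

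Descending induction on $j$ gives $v_S\in v(S)^{(k)}$. The maps $V_a\to\M_d$ have bounded degree, so $v(S)$ is contained in the union of $\{0\}$ and finitely many integer dilates of $E$. Therefore $E^{(k)}$ is nonempty.
\qed

\head{Proof of Theorem \ref{volumes}.}
Fix $R>0$. The set $\Lambda$ contains only finitely many curves. So by Lemma \ref{degree} there is a $\delta$ such that every irreducible subvariety of volume at most $R$ belongs to one of the varieties $S_{k,\delta}$. This proves the last assertion.

By Lemmas \ref{chow} and \ref{ordinal}, the volumes in $[0,R]$ form a compact, well-ordered set with an empty derived set of finite order. This holds for each dimension $k$ separately and for all dimensions together. Both sets in the theorem are thus closed and well ordered, of type at most $\omega^\omega$. By Proposition \ref{accumulation}, their type is exactly $\omega^\omega$.
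\qed

\head{Proof of Corollary \ref{nodivisor}.}
By Theorem \ref{volumes}, the volume takes infinitely many values on some $S_{1,\delta}$. In any projective compactification, the closures of these curves fall into finitely many flat families, by generic flatness and Noetherian induction. An $\R$-Cartier divisor has only finitely many degrees on them.
\qed

\section{Trees at punctures}

In this section we show that for polynomials the generic value is attained on a Zariski open set, and that the trees are constant there as well.

\head{Trees and critical heights.}
Let $G_f(z)=\lim d^{-n}\log^+|f^n(z)|$ be the escape rate of a polynomial $f$. Its values at the critical points $c_1,\dots,c_{d-1}\in\C$ are the {\em critical heights}, and
\begin{equation}\label{przytycki}
L(f)=\log d+\sum_jG_f(c_j).
\end{equation}
The largest critical height $M(f)$ is a proper function on $\MP_d$ \cite[Proposition 3.6]{BH}.

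When $M(f)>0$, let $T(f)$ be the tree of components of level sets of $G_f$, with its dynamics, and with the metric scaled so that the largest critical height is $1$. We use two facts.
\begin{enumerate}
\item The space of normalized trees is compact Hausdorff in the geometric topology, and $T(f)$ depends continuously on $f$ \cite{DM}.
\item The unordered list of critical heights is a continuous function of the tree, and its fibers are totally disconnected \cite{DP}.
\end{enumerate}

\head{Proof of Theorem \ref{finitetrees}.}
By Lemma \ref{degree}, the curves in question have bounded degree. By Noetherian induction, it suffices to show that each irreducible family $Z$ of irreducible curves in $\MP_d$ has a dense open subset on which the volume and the set of trees are constant. We may replace $Z$ by any irreducible variety that dominates it.

\begin{enumerate}

\medskip\item
Let $\cP\simeq\C^{d-1}$ be the space of monic centered polynomials with marked critical points. It is a finite branched cover of $\MP_d$. Lift the geometric generic curve of the family to $\cP$, take its smooth projective model, and spread out.

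We obtain a smooth projective family of curves over a smooth base $Z$, with finitely many disjoint sections, and a morphism from the complement of the sections to $\cP$. Each punctured fiber maps properly onto the given curve in $\MP_d$, with a constant degree $e$. After shrinking $Z$, there is near each section a regular function $t$ that vanishes on the section and is a local coordinate on every fiber.

\medskip\item
Fix a section. The coefficients of $f=f_{s,t}$ and the points $f^n(c_j)$ are convergent Laurent series in $t$, whose coefficients are regular functions of $s\in Z$. Let $A\geq0$ bound the pole orders of the coefficients of $f$. For a monic polynomial whose coefficients are bounded by $r\geq1$, we have
$$G_f(z)\leq\log\max(|z|,r)+O(1),$$
and $G_f(z)=\log|z|+O(1)$ when $|z|\geq2dr$. The constants depend only on $d$.

\medskip\item
We claim that, after shrinking $Z$, there are constants $\gamma_j$ such that
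\begin{equation}\label{rates}
G_{f_{s,t}}(c_j)\big/\log|1/t|\to\gamma_j\qquad\text{as }t\to0,
\end{equation}
locally uniformly in $s$. We use the identity $G_f(c_j)=d^{-n}G_f(f^n(c_j))$.

Suppose every series $f^n(c_j)$ has pole order at most $A$. Then the upper limit of the ratio is at most $A/d^n$ for every $n$, locally uniformly, and $\gamma_j=0$. Otherwise some $f^n(c_j)$ has pole order $N>A$. Remove from $Z$ the zeros of its leading coefficient. Then (\ref{rates}) holds with $\gamma_j=N/d^n$. Only finitely many closed sets are removed in this way, one at most for each section and each $j$.

\medskip\item
By (\ref{przytycki}), (\ref{rates}) and Green's formula, the mass of $dd^cL$ on a punctured fiber is the sum of all the $\gamma_j$ over all the sections. This mass is $e$ times the volume, so the volume is constant on $Z$.

\medskip\item
At each section some $\gamma_j$ is positive. Otherwise the subharmonic function $t\mapsto M(f_{s,t})$ would be $o(\log|1/t|)$, hence bounded above near $t=0$, contrary to the properness of $M$.

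\medskip\item
Let $Y\subset Z$ be compact and connected. For small $r>0$, let $\Gamma_r$ be the closure of
$$\{T(f_{s,t}): s\in Y,\ 0<|t|<r\}.$$
These sets are compact, connected and nested, so their intersection is nonempty and connected. By (\ref{rates}), every tree in the intersection has critical heights $\gamma_j/\max_i\gamma_i$. The intersection therefore lies in a totally disconnected set, and it is a single point.

Thus $T(f_{s,t})$ converges as $t\to0$, to a tree that does not depend on $s\in Y$. Any two points of $Z$ lie in such a set $Y$. So the tree at each section is constant on $Z$, which completes the proof.
\end{enumerate}
\qed

\section{Canonical heights}

In this section we prove Theorem \ref{heights}. We refer to \cite{BR} for dynamics and potential theory on the Berkovich line.

\head{Local terms.}
Let $K'=\C(B)$, and choose a lift $F$ of $f$. At a point $x\in B$ with local coordinate $t$, the map $f$ acts on the Berkovich line over the completed field of Puiseux series, where $\log|t|=-1$. Let $\mu_x$ be its equilibrium measure and $\xi_0$ the Gauss point. The function $e_x(p)=G_{F,x}(p)-\log\|p\|_x$ descends to $\P^1$ and extends continuously to the Berkovich line. It vanishes identically for $x$ outside a finite set $\Sigma\subset B$, and
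\begin{equation}\label{local}
\hhat_f(a)=\deg a+\sum_{x\in\Sigma}e_x(a).
\end{equation}

A {\em direction} at a type II point $\eta$ is a component of the complement of $\eta$. Call it {\em charged} if it has positive $\mu_x$-measure. By \cite[Ch.~10]{BR},
$$e_x(z)=e_x(\xi_0)+\int\log[z,w]\,d\mu_x(w),$$
where $[z,w]$ is the spherical kernel. Let $D$ be a direction at $\eta$ that does not contain $\xi_0$, and let $z\in D$. Then $[z,w]=[\eta,w]$ for $w\notin D$, and $[z,w]<[\eta,w]$ for $w\in D$. Consequently $e_x=e_x(\eta)$ on $D$ if $D$ is not charged. If $D$ is charged and $z\in D$ is at hyperbolic distance $\ell$ from $\eta$, then
\begin{equation}\label{drop}
0<e_x(\eta)-e_x(z)\leq\ell\,\mu_x(D).
\end{equation}

The residue characteristic is $0$. So a rational map sends all but finitely many directions at $\eta$ isomorphically onto directions at the image of $\eta$, and the induced map on directions is finite-to-one and onto. When $f$ is an isomorphism on $D$, we have $\mu_x(f(D))=d\,\mu_x(D)$.

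\head{Limit measures.}
We need two theorems of DeMarco and Faber.
\begin{enumerate}
\item If $f_t$ degenerates at $x$, then $m(f_t)$ converges, and the mass of the limit at each point of $\P^1(\C)$ is the $\mu_x$-measure of the corresponding direction at $\xi_0$ \cite[Theorem B]{DF1}.
\item For a map defined over $\C((t))$, every type II point of the Julia set is preperiodic \cite[\S3]{DF2}.
\end{enumerate}
If $f_t$ does not degenerate at $x$, the limit has no atoms and no direction at $\xi_0$ is charged. Every type II point is moved to $\xi_0$ by a M\"obius transformation over a finite extension of $K$. Hence some limit measure of $f$ has infinitely many atoms if and only if, at some place, some type II point has infinitely many charged directions.

Call a type II point {\em split} if it corresponds to a disk with center in $\C((t))$ and radius an integer power of $|t|$.

\begin{lemma}\label{nested}
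Suppose some limit measure of $f$ has infinitely many atoms. After a finite extension of $K$, and after replacing $f$ by a conjugate of an iterate, there are a point $x\in B$ and an integer $\ell\geq1$ with the following property. For every $k\geq1$, the values of $e_x$ at the split points at distance $k\ell$ from $\xi_0$ form a set with nonempty $k$-th derived set.
\end{lemma}

\proof
Let $\xi$ be a type II point with infinitely many charged directions, at a place $x$. Every neighborhood of $\xi$ contains all but finitely many of them, so $\xi$ lies in the support of $\mu_x$, which is the Julia set. Thus $\xi$ is preperiodic. Its forward images also have infinitely many charged directions. So we may assume that $\xi=\xi_0$ and that $\xi_0$ is fixed.

Call a direction at $\xi_0$ exceptional if $f$ does not map it isomorphically onto a direction. There are finitely many of these. Each charged direction reaches an exceptional one under iteration, because its measure is multiplied by $d$ at every step until it does. Hence there is a charged direction $D_0$ onto which infinitely many directions $D_1,D_2,\dots$ at $\xi_0$ are mapped isomorphically by iterates of $f$.

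The iterated preimages of $\xi_0$ equidistribute to $\mu_x$, so $D_0$ contains one of them, say $\xi_1$. Extend the field so that $\xi_1$ is split, and let $\ell$ be its distance from $\xi_0$.

Let $P_j$ be the set of split iterated preimages of $\xi_0$ at distance $j\ell$ from $\xi_0$, and let $\eta\in P_j$, with $f^N(\eta)=\xi_0$. All but finitely many $D_i$ are isomorphic images under $f^N$ of directions at $\eta$. So infinitely many directions $D$ at $\eta$, not containing $\xi_0$, are mapped isomorphically onto $D_0$ by iterates of $f$. Each of them is charged.

Since $\eta$ and $\xi_0$ are split, both $D$ and $D_0$ are identified with the open unit disk by coordinates defined over $\C((t))$. In these coordinates, the isomorphism $D\to D_0$ is a power series over $\C[[t]]$ whose linear coefficient is a unit. It is an isometry, and by Hensel's lemma it is bijective on points over $\C((t))$. The preimage $\eta_D\in D$ of $\xi_1$ is therefore split and at distance $\ell$ from $\eta$. So $\eta_D\in P_{j+1}$.

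The directions $D$ are disjoint, so their measures tend to $0$. By (\ref{drop}), $e_x(\eta)$ is an accumulation point of the numbers $e_x(\eta_D)$. Thus $e_x(P_j)\subset e_x(P_{j+1})^{(1)}$ for all $j$, and $e_x(\xi_0)\in e_x(P_k)^{(k)}$.
\qed

\head{Proof of Theorem \ref{heights}.}
By (\ref{local}), $\hhat_f(a)-\deg a$ is bounded. So the points of bounded height lie in finitely many of the varieties $S_\delta$ that parameterize the maps $B\to\P^1$ of degree $\delta$.

Let $Z\subset S_\delta$ be irreducible and closed, and not the single point $a=\infty$. A dense open subset of $Z\times B$ maps to $X_d\times\C$ by $(a,t)\mapsto(F_t,a(t))$. By (\ref{estimate}) and (\ref{green}), the mass of the admissible function $G_F(z,1)$ on the fiber over a general $a$ is $\hhat_f(a)$. So $\hhat_f$ is generically maximal on $S_\delta$, by Lemma \ref{family}. By Lemma \ref{ordinal}, $H(f,K')$ is closed and well ordered, of type at most $\omega^\omega$.

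Suppose we are in case (1), so that each type II point has finitely many charged directions. By (\ref{local}) and Noetherian induction, it suffices to show that each $e_x(a)$ is constant on a dense open subset of each irreducible $Z\subset S_\delta$. After shrinking $Z$, and using the coordinate $1/z$ if necessary, we can write
$$a=\sum_{i\geq0}\alpha_it^i$$
near $x$, with each $\alpha_i$ a regular function on $Z$. There is nothing to prove if all the $\alpha_i$ are constant. Otherwise let $\alpha_j$ be the first that is not, and let $\eta$ be the type II point with center $\sum_{i<j}\alpha_it^i$ and radius $|t|^j$. Then $a$ lies in the direction at $\eta$ labeled by $\alpha_j$, which does not contain $\xi_0$. On the dense open set where $\alpha_j$ avoids the finitely many charged directions, $e_x(a)=e_x(\eta)$. Hence $H(f,K')$ has only finitely many elements below any bound. It is unbounded, so its type is $\omega$.

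Suppose we are in case (2). Conjugation and iteration do not change the set of heights, so we may assume the conclusion of Lemma \ref{nested} over a finite extension $K_0=\C(B)$. At each point of $\Sigma$ other than $x$, fix a value in $\C^*$ whose direction at the Gauss point is not charged.

Let $\eta$ be a split point at distance $k\ell$ from $\xi_0$. Only countably many directions at $\eta$ are charged, so we can choose one that is not charged and does not contain $\xi_0$. A point $a\in \P^1(K_0)$ lies in this direction exactly when $a$, or $1/a$, has a prescribed jet of order $k\ell$ at $x$. By Riemann--Roch, there is a point $a$ with this jet and with the fixed values at the other points of $\Sigma$, whose degree is bounded independently of $\eta$. For this point,
$$\hhat_f(a)=\deg a+e_x(\eta)+\kappa,$$
where the constant $\kappa$ does not depend on $\eta$.

The numbers $e_x(\eta)$ therefore lie in finitely many translates of $H(f,K_0)$. By Lemma \ref{nested}, $H(f,K_0)^{(k)}$ is nonempty for every $k$, and $H(f,K_0)$ has type $\omega^\omega$. The same holds for any finite extension $K'$ of $K_0$, because $H(f,K')$ contains $[K':K_0]\cdot H(f,K_0)$.
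\qed

\end{document}
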